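\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\title{Leapfrogging of Vortex Rings with Arbitrary Cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider thin coaxial vortex rings, close enough together to interact
strongly, in an ideal or slightly viscous fluid. We show that they follow the
classical leapfrogging dynamics for any prescribed number of periods, whatever
the shape of their cores. For general cores this was known only on restricted
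time intervals. No relation between the viscosity and the initial thickness is
required, so the result covers Navier--Stokes flows that start from circular
vortex filaments. The proof adapts two devices from M.~Taylor's work on
rotating surfaces: an Arnold-type functional containing a large multiple of a
conserved momentum, and the use of functions that are zonal for a rapid
rotation.
\end{abstract}

\noindent{\bf Contents}

\noindent 1. Introduction

1.1. Properties of the Biot--Savart kernel

\noindent 2. Basic estimates

2.1. Conservation laws

2.2. Weak form of the vorticity equation

2.3. Short time localization

2.4. Loss of energy

\noindent 3. An Arnold-type functional

3.1. Zonal cutoffs

3.2. Concentration of the vorticity

\noindent 4. Motion of the cores

4.1. Velocity of the centers

4.2. An approximate conservation law

\noindent 5. Long time results

5.1. Convergence to the leapfrogging system

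5.2. Two equal rings

\section{Introduction}\label{c1}

Let $u$ be an incompressible flow on $\RR^3$ that is symmetric about an axis
and has no swirl. We work in the half plane $\Pi=\{x=(z,r):r>0\}$, where the
azimuthal vorticity satisfies
\beq
\frac{\pa\omega}{\pa t}+\pa_z(u_z\omega)+\pa_r(u_r\omega)
=\nu\Bigl(\pa_z^2\omega+\pa_r\frac{\pa_r(r\omega)}{r}\Bigr).
\label{eq}
\eeq
Here $\nu\ge0$, so both the Euler and the Navier--Stokes equations are included.
Helmholtz \cite{H} predicted in 1858 that two similar coaxial rings pass
through each other again and again. Our goal is to derive this from \eqref{eq}
for general thin rings.

Writing $B(x,R)$ for a closed disc, we take as initial data
\beq
\omega(0)=\sum_{i=1}^N\omega_i,\quad \supp\omega_i\subset B(x_i^0,\delta),\quad
0\le\omega_i\le A\delta^{-2},\quad \int\omega_i\,dx=2\pi\gamma_i,
\label{data}
\eeq
with $\omega_i$ smooth and $A\ge1$ fixed. No bound on derivatives is assumed.
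The large parameter is
\beq
L=\log\frac1\ep,\qquad \ep=\max(\delta,\sqrt\nu).
\label{L}
\eeq
The rings have radius near $1$ and lie at mutual distances of order $\ell$:
\beq
\gathered
L^{-1}\le\ell\le L^{-1/2},\qquad 1\le\gamma_i\le1+\frac{A}{L\ell},\\
x_i^0=(0,1)+\ell Y_i^0,\qquad |Y_i^0|\le A,\qquad
|Y_i^0-Y_j^0|\ge A^{-1}\ \ (i\ne j).
\endgathered
\label{scale}
\eeq
The formal theory, which goes back to Dyson \cite{Dy} and Hicks \cite{Hi},
places the $i$th ring at
\beq
X_i(t)=(Lt/2,1)+\ell\,Y_i(\tau),\qquad \tau=t/\ell^2,
\label{X}
\eeq
where $Y_i=(Y_i^z,Y_i^r)$ starts at $Y_i^0$ and solves
\beq
\frac{dY_i}{d\tau}=\sum_{j\ne i}\gamma_j\frac{J(Y_i-Y_j)}{|Y_i-Y_j|^2}
+\frac12\bigl(b_i-\kappa Y_i^r\bigr)e_z,\qquad
b_i=L\ell(\gamma_i-1),\quad \kappa=L\ell^2.
\label{ode}
\eeq
Here $e_z=(1,0)$, $e_r=(0,1)$, and $J(z,r)=(-r,z)$. The endpoint
$\ell=L^{-1/2}$ describes the leapfrogging of nearly equal rings. The endpoint
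$\ell=L^{-1}$ allows arbitrary positive circulations and leads to the system
of Marchioro and Negrini \cite{MN}.

Rigorous results on \eqref{ode} have been of two kinds. The first produces
particular solutions. For $\nu=0$ and $\ell=L^{-1/2}$, D\'avila, del Pino, Musso
and Wei \cite{DPMW} constructed solutions with specially prepared cores that
follow \eqref{ode} on a given interval of $\tau$, and periodic solutions are
constructed in \cite{GHH}. The corresponding dynamics for the Gross--Pitaevskii
equation had been derived by Jerrard and Smets \cite{JS}.

The second kind treats all data of the form \eqref{data}. One ring is handled
in \cite{BeCM}, and for all time in \cite{GJZ}. Well separated rings, which
move independently in the limit, are handled in \cite{BCM1}. For interacting
rings, Butt\`a, Cavallaro and Marchioro \cite{BCM2} derived the limit system at
the scale $\ell=L^{-1}$ for small $\tau$, reaching several overtakings for two
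rings when a further parameter is large. Donati, Hientzsch, Lacave and Miot
\cite{DHLM} derived it at the scale $\ell=L^{-1/2}$, again on a restricted
interval. These arguments depend on keeping the supports of the rings apart. In
\cite{DHLM} this is done in the radial direction, whereas two leapfrogging rings
have equal radii twice in every period. The question left open is whether
\eqref{ode} governs general data on {\it every} interval $0\le\tau\le T$. For
viscous flows that start from circular filaments, Gallay and \v{S}ver\'ak
\cite{GS2} have described one ring in great detail, and we know of no result
on leapfrogging.

Our contributions are the following.

\medskip\noindent
(A) We justify \eqref{ode} for all data \eqref{data}, on every interval
$[0,T]$, and at all the scales \eqref{scale}.

\medskip\noindent
(B) We do so uniformly in $\delta$ and $\nu$, which takes care of viscous flows
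that start from $N$ circular filaments.

\medskip\noindent
(C) For two equal rings, we show that the number of passages is at least a
positive power of $L$.

\medskip
In precise form, (A) and (B) say that for $0\le t\le T\ell^2$ and large $L$,
\beq
\frac1{2\pi}\int_{B(X_i(t),\,C\ell^2\log^2L)}\omega(t,x)\,dx\ \ge\
\gamma_i-C\,\frac{\log^2L}{L},
\label{main}
\eeq
where $C$ depends only on $N,A,T$. These discs are much smaller than the
distances between them. Since $\omega\ge0$ and its integral does not increase,
they contain almost all of the vorticity.

We make no attempt to confine the supports, which do develop long filaments
in the setting of \cite{GJZ}. Instead we take two ideas from Taylor's paper
\cite{T} on flows on a rotating surface. The first is to add to the energy a
large multiple of the momentum that comes from the symmetry of the problem
(\cite{T}, \S4.1). Here this shows that the vorticity outside the cores has
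mass about $1/L$, provided the cores exchange little circulation. The proviso
is a real difficulty. Stray vorticity moves at speed $L$ relative to the cores,
so the obvious bound for the exchange in a time $\ell^2$ is about $\ell$. That
would alter the speed of a ring by $L\ell$, which for $\ell=L^{-1/2}$ is as
large as the interaction we want to compute.

The second idea removes this difficulty. In \cite{T}, \S3.2, the large term of
the equation is a rotation whose kernel consists of the zonal functions, and
conservation laws bound the other terms in a weak norm. In our problem, the
fluid within a distance of order $1/L$ of a core circles it rapidly. We test
the equation against a cutoff that is zonal for this motion, that is, constant
on its orbits. The large term drops out, and the exchange of circulation is
reduced to about $1/L$.

The paper is laid out in this order. Section \ref{c2} contains estimates that
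do not involve the motion of the rings, ending with a bound on the energy lost
to viscosity. In \S\ref{c3} we introduce the zonal cutoffs and prove
concentration of the vorticity. In \S\ref{c4} we estimate the velocity of each
core and the rate of change of its circulation. In \S\ref{c5} we prove
\eqref{main} (Theorem \ref{t1}), its version for filaments (Corollary
\ref{fil}), and (C) (Theorem \ref{t2}).

Throughout, $0\le t\le1$ and $L$ is large. Constants $C$, and the required size
of $L$, depend only on $N$ and $A$, and on the parameters $K$ and $T$ once
these appear. We write $|n|$ for the mass of a positive measure $n$.

\subsection{Properties of the Biot--Savart kernel}\label{c1s1}

Let $m=m(t)$ be the measure $\omega\,dx/2\pi$. For $x=(z,r)$ and $y=(z',r')$,
set $d=|x-y|$ and $s=d^2/rr'$. The velocity is
\beq
u(x)=\int k(x,y)\,dm(y),\qquad k=-\frac1rJ\nabla_xg,\qquad
g(x,y)=\sqrt{rr'}\,F(s),
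\label{BS}
\eeq
where $F(s)=\int_0^\pi(2-2\cos\theta+s)^{-1/2}\cos\theta\,d\theta>0$. It is
classical (see \cite{FS}, \S2) that
\beq
\gathered
F(s)=\tfrac12\log(1/s)+O(1),\quad sF'(s)=-\tfrac12+O(s^{1/2})\qquad(s\to0),\\
F(s)+|sF'(s)|=O(s^{-3/2})\qquad(s\to\infty).
\endgathered
\label{F}
\eeq
Let $S$ be the strip $|r-1|<1/2$. From \eqref{F} we have
\beq
g=\sqrt{rr'}\,\log\frac1d+O(1),\qquad x,y\in S,\ d\le1,
\label{g1}
\eeq
and, for all $x,y\in\Pi$,
\beq
0\le g\le C(1+r^2)\Bigl(1+\log^+\frac1d\Bigr),\qquad
|\pa_zg|\le C\frac{\sqrt{rr'}}{d}.
\label{g2}
\eeq
For the first bound, note that if $d\le r/2$ then $g\le Cr\log(r/d)$, while if
$d\ge r/2$ then $r'\le3d$ and $g\le C\sqrt{rr'}s^{-1/2}\le Cr$. The second
follows from the boundedness of $sF'$ and the formula
$$
\nabla_xg=\frac12\sqrt{\frac{r'}r}\,F(s)\,e_r
+\sqrt{rr'}\,sF'(s)\Bigl(\frac{2(x-y)}{d^2}-\frac{e_r}r\Bigr).
$$
The same formula gives
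\beq
k(x,y)=\frac{J(x-y)}{d^2}+\frac1{2r}\Bigl(\log^+\frac1d\Bigr)e_z+O(1),
\qquad x\in S,\ y\in\Pi.
\label{k}
\eeq
Indeed, for $d\le1/4$ we use the first line of \eqref{F}. For $d\ge1/4$ we have
$r'\le7d$ and $s\ge d/11$, so every term is bounded.

\section{Basic estimates}\label{c2}

The aim of this section is to show that the energy stays close to that of $N$
rings of thickness $\ep$, and that the vorticity is not concentrated on a
scale much below $\ep$. For $\nu=0$ both facts are immediate from the
conservation laws. For $\nu\gg\delta^2$ the cores first spread by diffusion,
and we must bound the resulting loss of energy with the exact constant.

\subsection{Conservation laws}\label{c2s1}

The data \eqref{data} give a unique global smooth solution \cite{UY}, whose
vorticity is nonnegative and decays rapidly at infinity. Set $q=\omega/2\pi r$
and $dV=r\,dx$, so $dm=q\,dV$. The flow of $u$ preserves $dV$, and
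\beq
\pa_tq+u\cdot\nabla q=\nu\mathcal Lq,\qquad
\mathcal L=\pa_z^2+\pa_r^2+3r^{-1}\pa_r.
\label{q}
\eeq
We use the following standard facts (see \cite{FS}, \S3). The norms of $q$ in
$L^p(dV)$, $1\le p\le\infty$, do not increase. Nash's argument, in which $u$
plays no role, gives $\|q(t)\|_{L^\infty}\le C(\nu t)^{-3/2}|m(0)|$, with an
absolute constant. The impulse and the energy,
\beq
P=\int r^2\,dm,\qquad E=\iint g\,dm\,dm,
\label{PE}
\eeq
satisfy
\beq
\frac{dP}{dt}=0,\qquad \frac{dE}{dt}=-4\pi\nu\int q^2r^2\,dV.
\label{cons}
\eeq
We set $\sigma(t)=\max(\delta,\sqrt{\nu t})$ and $\lambda(t)=\log(1/\sigma(t))$.
Then $\ep\sqrt t\le\sigma(t)\le\ep$, and
\beq
|m(t)|\le\sum\gamma_i,\qquad \|q(t)\|_{L^\infty}\le C\sigma(t)^{-3}.
\label{crude}
\eeq

We also need one higher moment. Since $ru_r=-\int\pa_zg\,dm(y)$ and $\pa_zg$ is
antisymmetric in $(x,y)$,
$$
\frac d{dt}\int r^4\,dm=-2\iint(r^2-r'^2)\,\pa_zg\,dm\,dm+8\nu P.
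$$
By \eqref{g2} the integrand is bounded by $C(r^2+r'^2)$. Hence
\beq
\int r^4\,dm\le C.
\label{r4}
\eeq

\subsection{Weak form of the vorticity equation}\label{c2s2}

For $\varphi\in C_0^\infty(S)$ and positive measures $n,n'\le m$, put
$$
Q_\varphi(n,n')=\iint\nabla\varphi(x)\cdot k(x,y)\,dn(x)\,dn'(y).
$$
Equation \eqref{eq} gives
\beq
\frac d{dt}\int\varphi\,dm=Q_\varphi(m,m)+\nu\int\mathcal L^*\varphi\,dm,\qquad
\mathcal L^*=\pa_z^2+\pa_r^2-r^{-1}\pa_r.
\label{weak}
\eeq
We symmetrize, as in Delort \cite{De} and Schochet \cite{S}. The leading term
of \eqref{k} is antisymmetric, so
\beq
|\nabla\varphi(x)\cdot k(x,y)+\nabla\varphi(y)\cdot k(y,x)|
\le\|\nabla^2\varphi\|_{L^\infty}
+C\|\nabla\varphi\|_{L^\infty}\Bigl(1+\log^+\frac1d\Bigr).
\label{sym}
\eeq
The left side vanishes unless $x$ or $y$ lies in $\supp\nabla\varphi$. From
\eqref{crude} and $\log^+(1/d)\le2\lambda+\log^+(\sigma^2/d)$, we get
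$\int\log^+(1/d)\,dm(y)\le C\lambda$ for $x\in S$. Therefore
\beq
\Bigl|\frac d{dt}\int\varphi\,dm\Bigr|\le
C\bigl(\|\nabla^2\varphi\|_{L^\infty}+\lambda(t)\|\nabla\varphi\|_{L^\infty}
\bigr)\,m(\supp\nabla\varphi).
\label{flux0}
\eeq

\subsection{Short time localization}\label{c2s3}

We iterate \eqref{flux0}, following Marchioro \cite{M}. With a large constant
$C_1$, set
$$
R(t)=2\delta+C_1\sqrt{t\lambda(t)}.
$$
This function increases with $t$. We fix two times,
$$
t_0=L^{-20},\qquad t_1=c_1/L,
$$
with $c_1>0$ a constant so small that $R(t_1)\le1/16$. Note that
$R(t_0)\le L^{-5}$. Let $\Sigma=\{x_1^0,\dots,x_N^0\}$.

\begin{lemma}\label{tail}
For $t\le t_1$, the set where $\operatorname{dist}(x,\Sigma)\ge R(t)$ has
$m(t)$-measure at most $C\sigma(t)^{20}$.
\end{lemma}

\begin{proof}
Fix $t$, and set $R=R(t)$, $n=\lceil20\lambda(t)\rceil$, $h=R/2n$. For
$1\le j\le n$, mollifying an indicator function gives $0\le\varphi_j\le1$, equal
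to $0$ where $\operatorname{dist}(x,\Sigma)\le R/2+(j-1)h$ and to $1$ where
$\operatorname{dist}(x,\Sigma)\ge R/2+jh$, with $|\nabla\varphi_j|\le C/h$ and
$|\nabla^2\varphi_j|\le C/h^2$. Let $M_j=\int\varphi_j\,dm$ and
$M_0=\sum\gamma_i$. We apply \eqref{flux0} to $1-\varphi_j$. Since $|m|$ does not
increase and $M_j(0)=0$,
$$
M_j(t')\le C\int_0^{t'}\bigl(h^{-2}+h^{-1}\lambda(s)\bigr)M_{j-1}(s)\,ds,
\qquad t'\le t.
$$
Now $\int_0^t\lambda(s)\,ds\le2t\lambda(t)$, because
$\sigma(s)\ge\sigma(t)\sqrt{s/t}$. Iterating and using $n!\ge(n/e)^n$, we get
$$
M_n(t)\le M_0\Bigl(\frac{Cnt}{R^2}+\frac{Ct\lambda(t)}R\Bigr)^n
\le M_0\Bigl(\frac C{C_1^2}\Bigr)^n.
$$
For $C_1$ large this is at most $M_0e^{-n}$.
\end{proof}

We use \eqref{flux0} once more, with a cutoff at the scale $L^{-5}$ about
$x_i^0$. Together with the lemma, it gives
\beq
m\bigl(B(x_i^0,L^{-5})\bigr)=\gamma_i+O(\ep),\qquad 0\le t\le t_0.
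\label{start}
\eeq
The rest of $m$ then has mass $O(\ep)$.

\subsection{Loss of energy}\label{c2s4}

The next lemma is a localized form of the sharp smoothing estimate of Carlen
and Loss \cite{CL}, and is proved by their method.

\begin{lemma}\label{smooth}
Let $\nu>0$, $0<t\le t_1$, and $\sigma(t)\le R_*\le1/8$. Let $0\le\chi\le1$ be a
standard cutoff, equal to $1$ on $B(x_*,R_*)$ and supported in
$B(x_*,2R_*)\subset S$. Assume that the annulus $U$ between these discs is at
distance at least $R(t)$ from $\Sigma$, and that
$\gamma_*=\int\chi^2\,dm(0)\ge1$. Let $r_-$ be the minimum of $r$ on the larger
disc. Then
\beq
\int\chi^2q(t)^2\,dV\le\frac{(1+C\sigma(t))\gamma_*^2}{8\pi\nu t\,r_-},\qquad
\int\chi^2q(t)^3\,dV\le\frac C{(\nu t)^2}.
\label{CL}
\eeq
\end{lemma}

\begin{proof}
Take $\beta=1/2$ or $2/3$, and define $p(s)\in[1,3]$ by $1-1/p=\beta s/t$,
$0\le s\le t$. Set $f=\chi q^{p/2}$ and $I(s)=\int f^2\,dV$. For $s>0$ we have
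$q>0$ and
$$
pq^{p-1}\mathcal Lq=\mathcal L(q^p)-\frac{4(p-1)}p|\nabla q^{p/2}|^2.
$$
Thus \eqref{q} and integration by parts give
\beq
I'=\frac{p'}p\int f^2\log f^2\,dV-\frac{4\nu(p-1)}p\int|\nabla f|^2\,dV
+\mathcal R,
\label{I}
\eeq
where $\mathcal R$ collects the terms containing derivatives of $\chi$ or the
factor $\chi^2\log\chi^2$. By \eqref{k} and \eqref{crude},
$|u|\le C\sigma(s)^{-3}$ on $S$. By Lemma \ref{tail} and \eqref{crude},
$\int_Uq^p\,dV\le C\sigma(s)^{14}$. Hence
$$
|\mathcal R|\le C\bigl(R_*^{-2}+R_*^{-1}\sigma(s)^{-3}+t^{-1}\bigr)\sigma(s)^{14}
\le C\sigma(t)/t.
$$
The same computation with $p\equiv1$ shows that $\int\chi^2q\,dV\ge1/2$ on
$[0,t]$. H\"older's inequality then gives $I\ge1/8$.

The logarithmic Sobolev inequality on $\RR^2$ \cite{W} states that
$\int v^2\log v^2\le\log(\|\nabla v\|_{L^2}^2/\pi e)$ when $\|v\|_{L^2}=1$. We
use it in the coordinates $(r_-^{1/2}z,\,r_-^{-1/2}r^2/2)$, in which $dV$ is
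Lebesgue measure. With $v=f/\sqrt I$ and $G=\int|\nabla v|^2\,dV$, it yields
$\int v^2\log v^2\,dV\le\log(G/\pi er_-)$. So \eqref{I} implies
$$
\frac d{ds}\frac{\log I}p\le\frac{p'}{p^2}\log\frac G{\pi er_-}
-\frac{4\nu(p-1)}{p^2}G+\frac{C\sigma(t)}t
\le\frac{p'}{p^2}\log\frac{p'}{4\pi e^2\nu r_-(p-1)}+\frac{C\sigma(t)}t,
$$
where we maximized over $G$. Integrating, with $\theta=1-1/p$, we obtain
$$
(1-\beta)\log I(t)\le\log\gamma_*+\int_0^\beta
\log\frac{\beta}{4\pi e^2\nu t\,r_-\,\theta(1-\theta)}\,d\theta+C\sigma(t).
$$
For $\beta=1/2$ the integral equals $-\frac12\log(8\pi\nu tr_-)$. For
$\beta=2/3$ it is at most $C-\frac23\log(\nu t)$. This proves \eqref{CL}.
\end{proof}

We first take $x_*=(0,1)$ and $R_*=1/8$. With Lemma \ref{tail}, this gives
$\int q^3\,dV\le C\sigma(t)^{-4}$ when $t\le t_1$ and $\nu t\ge\delta^2$. When
$\nu t\le\delta^2$ the same bound follows from \eqref{data}. The $L^3$ norm does
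not increase, so \eqref{r4} and the Cauchy--Schwarz inequality give
\beq
\int q^2(1+r^2)\,dV\le C\sigma(\bar t)^{-2},\qquad \bar t=\min(t,t_1).
\label{L2}
\eeq

We now follow the energy. By \eqref{g1} and the positivity of $g$,
$$
E(0)\ge\sum r_i^0\gamma_i^2\log(1/\delta)-C,
$$
where $r_i^0$ is the radial coordinate of $x_i^0$. While $\nu t\le\delta^2$,
\eqref{cons} and \eqref{L2} show that the total loss is at most $C$. If
$\nu t\ge\delta^2$ and $t\le t_0$, then $R(t)\le t^{1/4}\le L^{-5}$, and we apply
Lemma \ref{smooth} at each $x_i^0$ with $R_*=t^{1/4}$. Outside these discs,
$\int q^2r^2\,dV\le C\sigma^{-3}\sigma^{10}$, by \eqref{crude}, \eqref{r4}, and
Lemma \ref{tail}. Thus
$$
-\frac{dE}{dt}\le\frac{1+Ct^{1/4}}{2t}\sum r_i^0\gamma_i^2+C.
$$
In all cases, then, the loss on $[0,t_0]$ is at most
$\sum r_i^0\gamma_i^2\log(\sigma(t_0)/\delta)+C$, and $\sigma(t_0)\le\ep$. After
$t_0$, \eqref{L2} gives $-dE/dt\le C\min(1/\bar t,\nu/\delta^2)$. This proves the
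first half of the following result.

\begin{proposition}\label{energy}
Set $\Lambda(t)=\log L+t\min(L,\nu/\delta^2)$. For $t_0\le t\le1$,
\beq
E(t)\ge L\sum r_i^0\gamma_i^2-C\Lambda(t).
\label{Elow}
\eeq
Moreover, for each $x\in\Pi$ and each positive measure $n\le m(t)$,
\beq
\int\log^+\frac1d\,dn(y)\le2L|n|+C,\qquad
\int\log^+\frac\ep d\,dm(y)\le C\log L.
\label{pot}
\eeq
\end{proposition}

To get \eqref{pot}, put $\ep_1=\ep L^{-10}\le\sigma(t_0)$. By \eqref{L2},
$\|\omega\|_{L^2(dx)}\le C/\ep_1$. Hence $\int\log^+(\ep_1/d)\,dm(y)\le C$, and
both bounds follow.

\section{An Arnold-type functional}\label{c3}

The impulse is the conserved momentum associated with translation along the
axis. In the spirit of \cite{T}, \S4.1, we form
\beq
\mathcal H=E-\frac L2P.
\label{H}
\eeq
A ring of thickness $\ep$, radius $r$, and mass $a$ contributes about
$L\Phi(r,a)$ to $\mathcal H$, where
\beq
\Phi(r,a)=ra^2-\tfrac12ar^2=\Phi(1,a)+a(a-1)(r-1)-\tfrac12a(r-1)^2.
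\label{Phi}
\eeq
The coefficient of $P$ is chosen so that $\Phi(\cdot,1)$ is stationary at $r=1$.
The use of energy to concentrate vorticity goes back to Turkington \cite{Tu}
and, for rings, to \cite{BeCM}. Energy and impulse are used together for
leapfrogging in \cite{JS} and \cite{DHLM}. In the version below, the vorticity
is divided according to its present position, regardless of the ring it came
from.

\subsection{Zonal cutoffs}\label{c3s1}

Consider a core of mass $a$ at $c=(z_c,r_c)$. To leading order, the velocity of
the nearby fluid relative to the core is
$$
a\Bigl(\frac{J(x-c)}{|x-c|^2}-\frac L{2r_c}e_z\Bigr)
=aJ\nabla_x\log h\Bigl(\frac{L(x-c)}{r_c}\Bigr),\qquad h(w)=|w|e^{w^r/2}.
$$
Near $w=0$ the level curves of $h$ are closed. They play the part of the
circles of latitude.

Fix $K\ge2A$ and set $\rho=1/(4KL)$. Take a smooth $\psi$ with values in
$[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. With
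$w=L(x-c)/r_c$, define $\zeta(x,c)=\psi(4Kh(w))$ for $|w|\le1$, and $\zeta=0$
otherwise. For $|r_c-1|\le1/10$, this function is smooth, equals $1$ on
$B(c,\rho/8)$, and is supported in $B(c,\rho)$. Its derivatives of order $j\le2$
are $O(L^j)$. By construction,
\beq
\Bigl(\frac{J(x-c)}{|x-c|^2}-\frac L{2r_c}e_z\Bigr)\cdot\nabla_x\zeta(x,c)=0.
\label{zonal}
\eeq

Given points $c_i=(z_i,r_i)$, $1\le i\le N$, we put
\beq
\zeta_i=\zeta(\cdot,c_i),\qquad a_i=\int\zeta_i\,dm,\qquad
\alpha=\sum|a_i-\gamma_i|,\qquad D=\Lambda+\frac\alpha\ell.
\label{defs}
\eeq
We consider only times $t\in[t_0,1]$ with $\Lambda(t)\le L^{1/2}$. We call
$(c_i)$ a {\it system of centers} at such a time if
\begin{gather}
|r_i-1|\le K\ell,\qquad |c_i-c_j|\ge\ell/K\ \ (i\ne j),\qquad
\alpha\le L^{-1/2},\label{B1}\\
\int(x-c_i)\,\zeta_i\,dm=0,\label{B2}\\
m\Bigl(\Pi\setminus\bigcup B(c_i,\rho/16)\Bigr)\le L^{-1/4}.\label{B3}
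\end{gather}
In that case the discs $B(c_i,\rho)$ are at least $\ell/2K$ apart, and
$\log L\le D\le2L^{1/2}$.

\subsection{Concentration of the vorticity}\label{c3s2}

\begin{proposition}\label{conc}
Let $(c_i)$ be a system of centers at time $t$. There are points $\bar x_i$ with
the following properties. If $n_i$ is the restriction of $m$ to
$B(\bar x_i,\sqrt\ep)$ and $n_0=m-\sum_{i\ge1}n_i$, then
\beq
|\bar x_i-c_i|\le\frac{CD}{L^2},\qquad 0\le a_i-|n_i|\le|n_0|\le\frac{CD}L,\qquad
\iint\Bigl|\log\frac d\ep\Bigr|\,dn_i\,dn_i\le CD.
\label{core}
\eeq
\end{proposition}

\begin{proof}
Set $m_i=\zeta_im$, $m_0=m-\sum_{i\ge1}m_i$, and
$$
\mu=\sum(\gamma_i-a_i),\qquad \Theta_i=\iint\log^+\frac d\ep\,dm_i\,dm_i.
$$
By \eqref{crude}, $|m_0|\le\mu$. We bound $\mathcal H$ from above.

A point $x\in\supp m_0$ is at distance at least $\rho/16$ from the discs in
\eqref{B3}. So \eqref{g2}, \eqref{pot}, and \eqref{B3} give
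$$
\int g(x,y)\,dm(y)\le C(1+r^2)L^{3/4}\le\frac L4(1+r^2).
$$
The terms of $\mathcal H$ that involve $m_0$ therefore add up to at most
$$
\frac L2\int(1+r^2)\,dm_0-\frac L2\int r^2\,dm_0\le\frac L2\mu.
$$
For distinct $i,j\ge1$, \eqref{g2} gives $\iint g\,dm_i\,dm_j\le C\log L$. For
$i=j$ we insert $\log(1/d)=L-\log^+(d/\ep)+\log^+(\ep/d)$ in \eqref{g1}. Since
$|r-r_i|\le1/L$ on $\supp m_i$, \eqref{pot} yields
$$
\iint g\,dm_i\,dm_i-\frac L2\int r^2\,dm_i\le
L\Phi(r_i,a_i)-\frac12\Theta_i+C\log L.
$$
On the other hand, \eqref{Elow} and the conservation of $P$ give
$\mathcal H\ge L\sum\Phi(r_i^0,\gamma_i)-C\Lambda$. Hence
\beq
\frac12\sum\Theta_i-\frac L2\mu\le
L\sum\bigl(\Phi(r_i,a_i)-\Phi(r_i^0,\gamma_i)\bigr)+C\Lambda.
\label{compare}
\eeq
By \eqref{Phi}, \eqref{scale}, and \eqref{B1}, replacing $r_i$ and $r_i^0$ by $1$
changes the right side by $O(1)$. Also
$$
\Phi(1,a_i)-\Phi(1,\gamma_i)=\tfrac32(a_i-\gamma_i)
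+2(\gamma_i-1)(a_i-\gamma_i)+(a_i-\gamma_i)^2.
$$
Thus the right side of \eqref{compare} is at most
$-\frac32L\mu+2A\alpha/\ell+C\Lambda$, and we conclude that
\beq
L\mu+\frac12\sum\Theta_i\le CD.
\label{coerc}
\eeq

Since $a_i\ge1/2$, there is $\bar x_i\in\supp m_i$ with
$\int\log^+(|x-\bar x_i|/\ep)\,dm_i\le2\Theta_i$. The mass of $m_i$ outside
$B(\bar x_i,\sqrt\ep)$ is then at most $4\Theta_i/L$. By \eqref{B2},
$$
a_i|\bar x_i-c_i|\le\int|x-\bar x_i|\,dm_i\le C\sqrt\ep+8\rho\,\Theta_i/L
\le CD/L^2.
$$
In particular $B(\bar x_i,\sqrt\ep)\subset B(c_i,\rho/32)$, where $\zeta_i=1$.
So $n_i\le m_i$ and $|n_0|\le\mu+4\sum\Theta_i/L$. Now \eqref{core} follows from
\eqref{coerc} and \eqref{pot}.
\end{proof}

As a consequence, the left side of \eqref{B3} is in fact $O(L^{-1/2})$.

\section{Motion of the cores}\label{c4}

We now let the centers move so that \eqref{B2} is preserved. We will show that
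their velocities are close to
\beq
V_i=\frac{a_iL}{2r_i}e_z+W_i,\qquad
W_i=\sum_{j\ne i}a_j\frac{J(c_i-c_j)}{|c_i-c_j|^2},
\label{V}
\eeq
and that the masses $a_i$ vary slowly. Note that $|V_i|\le CL$.

Both computations use the fields $u_j=\int k(\cdot,y)\,dn_j(y)$ of the cores,
$1\le j\le N$. By \eqref{k}, \eqref{core}, and $L\ell\ge1$,
\begin{align}
\sum_{j\ne i}u_j(x)&=W_i+O\bigl(D+\ell^{-2}|x-c_i|\bigr),
&&|x-c_i|\le\rho,\label{uj}\\
u_i(x)&=a_i\frac{J(x-c_i)}{|x-c_i|^2}+O(D),
&&\rho/8\le|x-c_i|\le\rho.\label{ui}
\end{align}
In each case $d\ge1/CL$, so the logarithmic term of $k$ is $O(D)$. Moving a core
by $CD/L^2$, or changing its mass by $CD/L$, also produces an error $O(D)$.

For the stray vorticity $n_0$ we use \eqref{sym} and \eqref{pot}. If $n\le m$,
$|\nabla\varphi|\le M$, and $|\nabla^2\varphi|\le ML$, they give
\beq
|Q_\varphi(n_0,n)+Q_\varphi(n,n_0)|\le CM|n_0|\,(L|n|+1).
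\label{stray}
\eeq

\subsection{Velocity of the centers}\label{c4s1}

Let $(c_i)$ be a system of centers at time $t$. Put
$\varphi(x,c)=(x-c)\zeta(x,c)$ and $\mathcal F(t,c)=\int\varphi\,dm(t)$, so that
\eqref{B2} reads $\mathcal F(t,c_i)=0$. The function $\mathcal F$ is $C^1$. At
$c=c_i$, the matrix $\pa_c\varphi$ is bounded, and it is minus the identity on
$\supp n_i$. Hence
\beq
\pa_c\mathcal F(t,c_i)=-a_i\,\mathrm{Id}+O(D/L),
\label{Fc}
\eeq
which is invertible.

We compute $\pa_t\mathcal F$ by applying \eqref{weak} to the components of
$\varphi$. The viscous term is $O(\nu L)=O(1)$, and
$$
Q_\varphi(m,m)=Q_\varphi(n_i,n_i)+\sum_{j\ne0,i}Q_\varphi(n_i+n_0,n_j)
+\bigl[Q_\varphi(n_i,n_0)+Q_\varphi(n_0,n_i)+Q_\varphi(n_0,n_0)\bigr].
$$
The bracket is $O(D)$, by \eqref{stray} with $M=C$. The middle sum is
$a_iW_i+O(D)$, by \eqref{uj} and \eqref{core}. In the first term
$\nabla\varphi$ is the identity, so the antisymmetric part of $k$ contributes
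nothing. By \eqref{core},
$$
Q_\varphi(n_i,n_i)=e_z\iint\frac1{2r}\log\frac1d\,dn_i\,dn_i+O(1)
=\frac{a_i^2L}{2r_i}e_z+O(D).
$$
Thus $\pa_t\mathcal F=a_iV_i+O(D)$. By \eqref{Fc} and the implicit function
theorem, $c_i$ extends to a $C^1$ solution of \eqref{B2} for nearby times, and
at time $t$,
\beq
\frac{dc_i}{dt}=V_i+O(D).
\label{cdot}
\eeq

\subsection{An approximate conservation law}\label{c4s2}

Along these curves,
$$
\pa_t\zeta_i=-\dot c_i\cdot\nabla\zeta_i
-\frac{\dot r_i}{r_i}(x-c_i)\cdot\nabla\zeta_i,
$$
and the last term is $O(L)$. On $\supp\nabla\zeta_i$ we have $m=n_0$. Hence
\eqref{weak} gives
$$
\frac{da_i}{dt}=\int\Bigl(\sum_{j=1}^Nu_j-\dot c_i\Bigr)\cdot\nabla\zeta_i\,dn_0
+Q_{\zeta_i}(n_0,n_0)+O(D).
$$
By \eqref{stray} with $M=CL$, the second term is $O(D^2)$. By \eqref{uj},
\eqref{ui}, and \eqref{cdot}, on $\supp\nabla\zeta_i$ we have
$$
\sum_{j=1}^Nu_j-\dot c_i=
a_i\Bigl(\frac{J(x-c_i)}{|x-c_i|^2}-\frac L{2r_i}e_z\Bigr)+O(D+\kappa^{-1}).
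$$
The main term is of size $L$, but by \eqref{zonal} it is orthogonal to
$\nabla\zeta_i$. Since $\int|\nabla\zeta_i|\,dn_0\le CD$, we obtain the central
estimate
\beq
\Bigl|\frac{da_i}{dt}\Bigr|\le CD(D+\kappa^{-1}).
\label{adot}
\eeq

It remains to start the construction. At $t=t_0$, \eqref{start} shows that the
map $c\mapsto\int x\,\zeta(x,c)\,dm\big/\int\zeta(x,c)\,dm$ takes
$B(x_i^0,2L^{-5})$ into itself. Let $c_i(t_0)$ be a fixed point. These points
form a system of centers, with $\alpha=O(\ep)$ and with strict inequalities in
\eqref{B1}. They can be continued as long as these inequalities stay strict,
because $\dot c_i$ is bounded and Proposition \ref{conc} improves \eqref{B3}.

Finally we rescale as in \eqref{X}, writing $c_i=(Lt/2,1)+\ell y_i(\tau)$. Since
$\alpha\le\ell D$ and $\kappa(\gamma_i-1)\le A\ell$,
$$
L\ell\Bigl(\frac{a_i}{r_i}-1\Bigr)
=b_i-\kappa y_i^r+L\ell(a_i-\gamma_i)+O(\ell D).
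$$
Let $\mathcal V_i(Y)$ denote the right side of \eqref{ode}. We have proved the
following.

\begin{proposition}\label{motion}
There is a $C^1$ family of systems of centers, starting at $t=t_0$ with
$|y_i-Y_i^0|+\alpha\le CL^{-4}$, along which
\begin{gather}
\frac{dy_i}{d\tau}=\mathcal V_i(y)+\frac{L\ell}2(a_i-\gamma_i)e_z+O(\ell D),
\label{y}\\
\Bigl|\frac{da_i}{d\tau}\Bigr|\le C(\ell D)^2+\frac{CD}L.\label{a}
\end{gather}
Within the range $t\le1$, $\Lambda\le L^{1/2}$, it continues at least until one
of the inequalities \eqref{B1} becomes an equality.
\end{proposition}

\section{Long time results}\label{c5}

What is left concerns the ordinary differential inequalities
\eqref{y}--\eqref{a}. In \S\ref{c5s1} we compare them with \eqref{ode} by
Gronwall's inequality. In \S\ref{c5s2} we use a first integral to reach much
longer times.

\subsection{Convergence to the leapfrogging system}\label{c5s1}

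Solutions of \eqref{ode} are global. Indeed, the singular terms cancel in the
derivative of $\sum\gamma_i|Y_i|^2$, so this quantity grows at most
exponentially. Collisions are then excluded by the conservation of
$$
\sum_{i<j}\gamma_i\gamma_j\log|Y_i-Y_j|
+\sum_i\gamma_i\Bigl(\frac\kappa4(Y_i^r)^2-\frac{b_i}2Y_i^r\Bigr).
$$
Since $1\le\gamma_i\le1+A$, $0\le b_i\le A$, and $0<\kappa\le1$, we can choose
$K=K(N,A,T)\ge2A$ with
\beq
|Y_i(\tau)|\le K/2,\qquad |Y_i(\tau)-Y_j(\tau)|\ge2/K,\qquad 0\le\tau\le T.
\label{K}
\eeq

\begin{theorem}\label{t1}
Given $N$, $A$, and $T$, there exist $C$ and $L_0$ with the following property.
If $\nu\ge0$ and \eqref{data}--\eqref{scale} hold with $L\ge L_0$, then the
solution of \eqref{eq} satisfies \eqref{main} for $1\le i\le N$ and
$0\le t\le T\ell^2$. For $t\ge L^{-20}$, the disc in \eqref{main} can be replaced
by a disc of radius $\sqrt\ep$ contained in it.
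\end{theorem}

\begin{proof}
For $t\le t_0$ we have $|X_i(t)-x_i^0|\le CL^{-19}$, and \eqref{main} follows from
\eqref{start}. For $t_0\le t\le T\ell^2$ we have $\Lambda\le\log L+T$, and we use
Proposition \ref{motion}, with $K$ as in \eqref{K}. Now
$$
\ell D=\ell\Lambda+\alpha,\qquad D/L\le\Lambda/L+\alpha.
$$
So \eqref{a} gives $|d\alpha/d\tau|\le C(\alpha+L^{-1}\log^2L)$ almost everywhere,
as long as the centers exist. Hence
\beq
\alpha\le CL^{-1}\log^2L,\qquad D\le C\log^2L.
\label{alpha}
\eeq
Then \eqref{y} becomes $dy_i/d\tau=\mathcal V_i(y)+O(\ell\log^2L)$. The field
$\mathcal V$ is Lipschitz on the set where $|y_i-y_j|\ge1/K$, so
\beq
|y_i-Y_i|\le C\ell\log^2L.
\label{close}
\eeq
For large $L$, \eqref{K}, \eqref{alpha}, and \eqref{close} keep the inequalities
\eqref{B1} strict. Thus the centers exist up to $\tau=T$. By \eqref{core}, the
disc $B(\bar x_i,\sqrt\ep)$ lies within $C\ell^2\log^2L$ of $X_i(t)$, and it
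carries mass at least $\gamma_i-\alpha-CD/L$.
\end{proof}

If $\nu>0$ is fixed and $\delta\to0$, then $L$ and the constants do not change.
Also, a lower bound for the mass of a compact set is inherited by weak limits.
This gives the following.

\begin{corollary}\label{fil}
Let $L=\frac12\log(1/\nu)\ge L_0$, and assume \eqref{scale}. Consider a solution
of \eqref{eq} whose initial vorticity consists of point masses $2\pi\gamma_i$ at
the points $x_i^0$, obtained as a limit of solutions with data \eqref{data} as
$\delta\to0$. Then \eqref{main} holds for $0<t\le T\ell^2$.
\end{corollary}

This is the way solutions with filament data are constructed in \cite{FS}. For
their uniqueness, see \cite{GS1} and \cite{LL}.

\subsection{Two equal rings}\label{c5s2}

Let $N=2$, $\gamma_1=\gamma_2=1$, and $\ell=L^{-1/2}$. By \eqref{ode}, the
difference $Y_1-Y_2$ moves on a level curve of
$$
H(w)=2\log|w|+\tfrac14(w^r)^2.
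$$
Each of these curves is closed and surrounds the origin. During one turn, each
ring passes once through the other.

\begin{theorem}\label{t2}
In this setting, let $T_L=L^{1/7}$. If $\nu\le\delta^2$, in particular for the
Euler equation, one may take $T_L=L^{1/2}(\log L)^{-3}$. For large $L$ there are
$C^1$ curves $c_1,c_2$, defined for $t_0\le t\le T_L/L$, such that
\beq
\frac1{2\pi}\int_{B(c_i(t),\,1/L)}\omega(t,x)\,dx=1+o(L^{-1/2}).
\label{two}
\eeq
The vector $w=(c_1-c_2)/\ell$ satisfies $H(w)=H(Y_1^0-Y_2^0)+o(1)$, and it turns
monotonically about the origin at least $T_L/C$ times. The errors are uniform
in $t$, $\nu$, and the data, and $C$ depends only on $A$.
\end{theorem}

\begin{proof}
Let $\bar\Lambda=\Lambda(T_L/L)$ and $\theta=T_L\ell\bar\Lambda^2$. In general
$\bar\Lambda\le\log L+T_L$, and if $\nu\le\delta^2$ then $\bar\Lambda\le2\log L$.
In either case $\theta\to0$ as $L\to\infty$.

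We apply Proposition \ref{motion}, with $K$ to be fixed below. By \eqref{B1},
$\alpha\le\ell$, so $D\le2\bar\Lambda$. Set $b(\tau)=(a_1-a_2)/\ell$. From
\eqref{a},
$$
|db/d\tau|\le C\ell\bar\Lambda^2,\qquad |b|\le\alpha/\ell\le C\theta.
$$
With $H_b(w)=H(w)-\frac12bw^r$, \eqref{y} gives
\beq
\frac{dw}{d\tau}=J\nabla H_b(w)+O(\ell\bar\Lambda),\qquad
\frac d{d\tau}(y_1^r+y_2^r)=O(\ell\bar\Lambda).
\label{w}
\eeq
By \eqref{B1}, $|w|\ge1/K$ and $|w^r|\le2K$, so $\nabla H_b(w)$ is bounded. Hence
the derivative of $H_{b(\tau)}(w(\tau))$ is $O(\ell\bar\Lambda^2)$. It follows
that $H(w)$ and $y_1^r+y_2^r$ stay within $C\theta$ of their initial values.

For large $L$ both deviations are less than $1$. This confines $w$ to an
annulus, and $y_i^r$ to an interval, that depend only on $A$. We can therefore
fix $K=K(A)$ so that the inequalities \eqref{B1} remain strict, and the centers
exist up to $\tau=T_L$. Proposition \ref{conc} gives \eqref{two}. Finally, by
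\eqref{w}, the angular velocity of $w$ is
$$
\frac{2+\frac12(w^r)^2}{|w|^2}+o(1),
$$
which is bounded below by a positive constant.
\end{proof}

\noindent{\sc Remark.} These results concern the mass of the vorticity, not its
support, and they use that all the rings have the same sign. We do not claim
that general cores leapfrog forever, or that the powers of $L$ in Theorem
\ref{t2} are optimal.

\end{document}
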